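\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{pro}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\PV}{\operatorname{PV}}
\newcommand{\A}{\mathcal A}
\newcommand{\step}[1]{\par\smallskip\noindent{\bf #1}\quad}

\begin{document}

\title{\bf Peach--Koehler dynamics of curved dislocations\\ as a limit of the Peierls--Nabarro model,\\ with an algebraic error}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the evolutionary Peierls--Nabarro model in a two-dimensional slip plane, with anisotropic elasticity and cores of width $\e$. The known limit for curved dislocations is motion by curvature. It is only the first term of an expansion in $1/|\log\e|$, and it does not see the interaction between dislocations. We prove that the solution follows the complete non-local Peach--Koehler dynamics up to a power of $\e$, provided the self-force is cut off at a core radius that we compute explicitly. No regularity is required of the lines. They may have both orientations, their number may grow like a power of $1/\e$, and the result holds through collapse, merging and annihilation.
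\end{abstract}

\noindent{\small{\bf AMS Classification:} 35R11, 35B25, 35D40, 53E10, 74C99.}\\
{\small{\bf Keywords:} Peierls--Nabarro model, dislocation dynamics, self-force, core radius, rate of convergence.}

\section{Introduction}

Given an even positive function $g$ on the unit circle, consider the operator
$$Lu(x)=\PV\int_{\R^2}\big(u(x+z)-u(x)\big)K(z)\,dz,\qquad K(z)=\frac{g(z/|z|)}{|z|^3}.$$
Its symbol is $-m$, where $m(p)=\frac\pi2\int_{S^1}|p\cdot\omega|\,g(\omega)\,d\omega$. The choice $g=1/(2\pi)$ gives $L=-(-\Delta)^{1/2}$. Isotropic elasticity with Poisson ratio in $(-1,\frac12)$ leads to an operator of this form, in general with non-constant $g$ (see \cite{GaM}). In the scaling of Gonz\'alez and Monneau \cite{GM}, the Peierls--Nabarro model with periodic misfit potential $W$ and applied stress $\sigma$ reads
\begin{equation}\label{PN}
\e u^\e_t=Lu^\e-\frac1\e W'(u^\e)+\sigma(t,x)\quad\mbox{on }(0,\infty)\times\R^2,\qquad u^\e(0,\cdot)=u_0 .
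\end{equation}
Let $L_1$ be the operator with symbol $-|\xi|$ on the line. The core of a straight dislocation is the layer solution
\begin{equation}\label{layer}
L_1\phi=W'(\phi),\qquad \phi'>0,\qquad \phi(-\infty)=0,\quad\phi(0)=\tfrac12,\quad\phi(+\infty)=1 .
\end{equation}
It defines a mobility $\gamma$ and a width $\ell$ by
$$\gamma^{-1}=\int_\R(\phi')^2,\qquad \log\ell=\iint_{\R^2}\phi'(\xi)\phi'(s)\log|\xi-s|\,d\xi\,ds .$$

In discrete dislocation dynamics the slip $v(t,x)$ is an integer, and the dislocations are the boundaries of the sets $\{v\ge k\}$. Each one moves along its outer normal $\nu$ with a velocity proportional to the Peach--Koehler force:
\begin{equation}\label{DD}
V=\gamma\, m(\nu)\left(\sigma(t,x)+\int_{\R^2}J_\e(z)\big(v(t,x+z)-k+\tfrac12\big)\,dz\right).
\end{equation}
The integral contains both the self-force and the force of all other lines. The self-force diverges logarithmically for the kernel $K$, so one removes a core:
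$$J_\e(z)=K(z)\,1_{\{|z|>\e\, r(z/|z|)\}} .$$
Usually $r$ is a fitting parameter. We show that \eqref{PN} selects it, and that \eqref{DD} is then exact up to a power of $\e$. Given a unit vector $e_1$, use the coordinates of an orthonormal frame $(e_1,e_2)$ and put
$$a(p)=m(p,-1),\qquad \beta(p)=\int_\R\frac{K(1,p+y)-K(1,p)1_{\{|y|<1\}}}{2|y|}\,dy\qquad(p\in\R).$$
The core radius in the direction $e_1$ is defined by
\begin{equation}\label{radius}
\log r(e_1)=\log\big(\ell\,a(0)\big)+\frac1{K(1,0)}\left(\frac{a'(0)^2}{2\pi a(0)}-\beta(0)\right).
\end{equation}
This is a smooth even function of $e_1$, independent of the sign of $e_2$. For the half-Laplacian, $\beta(0)=(\log2-1)/(2\pi)$ and $r={\rm e}\,\ell/2$. For the classical profile $\frac12+\frac1\pi\arctan(\xi/\xi_0)$ one has $\ell=2\xi_0$.

\subsection{Statement of the main result}

We work under the following assumptions.

\smallskip\noindent{\bf (A)}\\
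{\bf i) The kernel.} $g$ is smooth, even and positive.\\
{\bf ii) The potential.} $W$ is smooth and $1$-periodic, $W=0$ on $\Z$, $W>0$ elsewhere, and $W''(0)>0$.\\
{\bf iii) The data.} $\sigma$ is bounded and Lipschitz on $[0,\infty)\times\R^2$, and $u_0$ is bounded and uniformly continuous. Both may depend on $\e$.

\smallskip
We set $\Lambda=\|\nabla_x\sigma\|_\infty$ and $C_1=\gamma\max_{S^1}m$. Sub and supersolutions of \eqref{DD} are meant in the viscosity sense of Section \ref{s2}.

\begin{theo}\label{main}{\bf (Convergence to the Peach--Koehler dynamics)}\\
There is an absolute constant $\theta>0$, and under (A) there is $\e_0>0$ depending only on $g$ and $W$, such that the following holds for $0<\e\le\e_0$. Assume that
$$T,\ \|u_0\|_\infty,\ \|\sigma\|_\infty,\ {\rm Lip}(\sigma)\ \le\ \e^{-\theta},\qquad \delta:=\e^\theta\exp(C_1\Lambda T)\le1 .$$
Let $\underline v$ be a subsolution and $\overline v$ a supersolution of \eqref{DD}, with $r$ given by \eqref{radius} and $|\underline v|,|\overline v|\le2\e^{-\theta}$. If
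$$\underline v(0,y)-\e^{2/3}<u_0(x)<\overline v(0,y)+\e^{2/3}\qquad\mbox{whenever }|x-y|\le\delta,$$
then the solution of \eqref{PN} satisfies
$$\underline v-\e^{2/3}<u^\e<\overline v+\e^{2/3}\qquad\mbox{on }[0,T]\times\R^2 .$$
\end{theo}

Thus $u^\e$ is trapped between two solutions of the same law \eqref{DD}, whose initial lines are displaced by a power of $\e$. The theorem covers bounded stresses on times of order one. It also covers stresses of order $|\log\e|$ on times of order $1/|\log\e|$, where loops can grow and merge. For straight parallel lines and the half-Laplacian, \eqref{DD} is the ODE system of \cite{GM}.

At a topological change the two solutions might separate. The next statement shows that this is rare. Say that $u_0$ is \emph{$\delta$-close} to a step function $v_0$ if
$$\min_{|y-x|\le\delta}v_0(y)-\e^{2/3}<u_0(x)<\max_{|y-x|\le\delta}v_0(y)+\e^{2/3}\qquad\mbox{for all }x .$$
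The usual superpositions of layers have this property.

\begin{cor}\label{rate}{\bf (Rate of convergence through singularities)}\\
Let $\e,T,\sigma,\delta$ be as in Theorem \ref{main}. Let $w_0$ be $B$-Lipschitz, with $B>0$ and $|w_0|\le\frac12\e^{-\theta}$. Let $v^\lambda$ be the solution of \eqref{DD} starting from $\lfloor w_0-\lambda\rfloor$ given by Proposition \ref{perron}. For every $(t,x)\in[0,T]\times\R^2$, and for all $\lambda\in[0,1]$ outside a set of measure at most $6B\delta$, we have
$$|u^\e(t,x)-v^\lambda(t,x)|<\e^{2/3}$$
for every $u_0$ that is $\delta$-close to $\lfloor w_0-\lambda\rfloor$.
\end{cor}

\begin{cor}\label{loop}{\bf (Lifetime of a circular loop)}\\
Let $g=1/(2\pi)$, $\sigma=0$ and $u_0=\phi((R_0-|x|)/\e)$, with $R_0>0$ fixed. Then $T_\e=\sup\{t:\ \sup u^\e(t,\cdot)\ge\frac12\}$ satisfies
$$T_\e=\frac{2\pi}\gamma\int_{\sqrt\e}^{R_0}\frac{\rho\,d\rho}{\log(8\rho/(\e\ell))}+O(\e^\theta).$$
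\end{cor}

In particular $T_\e$ has the asymptotic series $\frac{\pi R_0^2}{\gamma}\sum_{j\ge0}j!\,2^{-j}\big(\log\frac{8R_0}{\e\ell}\big)^{-j-1}$. Motion by curvature gives only its leading behavior. Any other constant value of $r$ would change the term of order $|\log\e|^{-2}$.

\begin{rem}{\rm
The exponent $\theta$ produced by the proof is small and far from optimal. The proof uses the maximum principle, so it is limited to one slip plane and a scalar slip. The sharp cut-off is not essential: see Remark \ref{smooth}.}
\end{rem}

\subsection{Brief review of the literature}

For straight dislocations, the passage from \eqref{PN} to particles with $1/x$ interactions is due to Gonz\'alez and Monneau \cite{GM}. It was extended to other powers of the Laplacian in \cite{DFV,DPV}, to collisions in \cite{PaV,MeP}, and to many particles in \cite{PS}.

For curved dislocations, Imbert and Souganidis \cite{IS} obtained anisotropic motion by curvature on the time scale $1/|\log\e|$, assuming the existence of certain correctors. Patrizi and Vaughan \cite{PV1,PV2} gave a complete proof for the half-Laplacian and finitely many nested loops, in any dimension $n\ge2$. Their loops move independently in the limit, and the interaction appears in \cite{PV1} only as a formal correction of order $1/|\log\e|$. Interacting fronts were derived by Hasani and Patrizi \cite{HP} for $(-\Delta)^s$ with $s<\frac12$, where the self-force is finite, assuming a smooth limit flow. To our knowledge, no convergence result beyond the leading logarithm was available for curved lines in the physical case $s=\frac12$.

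Non-local laws of the form \eqref{DD} were studied by Alvarez, Hoch, Le Bouar and Monneau \cite{AHLM}. We use the monotone formulation of Slep\v cev \cite{Sl} and of Forcadel, Imbert and Monneau \cite{FIM}. The convergence of such laws to motion by curvature is proved in \cite{DFM,DKP}. In mechanics, the expansion of the stress near a curved line goes back to Brown \cite{Br} and to Gavazza and Barnett \cite{GB}, and Lemma \ref{near} is a version of it. Core regularizations for simulations are discussed in \cite{CAWB}.

Our proof draws on several known ideas. The layer with a corrector comes from \cite{GM}, and testing a phase field with smooth fronts comes from Barles and Souganidis \cite{BS}. Testing at a fixed small scale to obtain a rate is in the spirit of Caffarelli and Souganidis \cite{CaS}. Inserting a $C^{1,1}$ curve between two fronts is Ilmanen's device \cite{Il}. The new points are a barrier that is accurate up to a power of $\e$, which identifies \eqref{radius}, and a comparison argument for rough interacting fronts that keeps this accuracy.

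\subsection{Organization of the paper}

Section \ref{s2} deals with viscosity solutions. Section \ref{s3} collects the preliminary results and introduces a notion of approximate solution that covers both models. Theorem \ref{main} is proved in Section \ref{s4}, and the corollaries in Section \ref{s5}. Section \ref{s6} constructs the barrier for \eqref{PN}.

Constants $C,c>0$ depend only on $g$ and $W$, and $\e$ is always small. We write $q=\e^{2/3}$ and $D_\rho=(-\rho,\rho)^2$. We fix a smooth even function $\chi$, non-increasing on $[0,\infty)$, equal to $1$ on $[-1,1]$ and to $0$ outside $[-2,2]$.

\section{Viscosity solutions}\label{s2}

Equation \eqref{PN} has a unique continuous viscosity solution, and the comparison principle holds; see \cite{BI} and \cite[Section 2]{GM}. For \eqref{DD} we use the following notion.

\begin{defi}\label{visc}{\bf (Sub and supersolutions of \eqref{DD})}\\
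A bounded upper semicontinuous function $v:[0,\infty)\times\R^2\to\Z$ is a subsolution if, whenever $\zeta\in C^1$ and $v-\zeta$ has a local maximum at $(t,x)$ with $t>0$, we have at this point
$$\zeta_t\le\gamma\,m(\nabla\zeta)\left(\sigma+\int J_\e(z)\big(v(t,x+z)-v(t,x)+\tfrac12\big)\,dz\right).$$
It is a supersolution if $-v$ is a subsolution for the stress $-\sigma$. A solution is a subsolution whose lower semicontinuous envelope $v_*$ is a supersolution.
\end{defi}

For both equations, the subsolution inequality also holds at a point $(t^*,x^*)$ that is a maximum only relative to $\{t\le t^*\}$. To see this, add $n(t-t^*)_+^2+|(t,x)-(t^*,x^*)|^2$ to the test function and let $n\to\infty$.

\begin{pro}\label{perron}{\bf (Perron's method)}\\
Fix $N$. To each upper semicontinuous $v_0:\R^2\to\Z$ with oscillation at most $N$ one can associate a solution $v$ of \eqref{DD} such that
$$\min v_0\le v\le\max v_0,\qquad (v_0)_*\le v_*(0,\cdot)\le v(0,\cdot)\le v_0 .$$
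The map $v_0\mapsto v$ is monotone and commutes with the addition of integers.
\end{pro}

\begin{proof}
We follow \cite{Is}. Let $V=C_1(\|\sigma\|_\infty+(N+1)\|J_\e\|_{L^1})$ and
$$v^-(t,x)=\min_{|y-x|\le Vt}(v_0)_*(y),\qquad v^+(t,x)=\max_{|y-x|\le Vt}v_0(y).$$
Since $V$ bounds all velocities, $(v^-)^*$ is a subsolution and $(v^+)_*$ is a supersolution. Let $v$ be the supremum of the subsolutions lying between $v^-$ and $v^+$. By Fatou's lemma and the usual stability argument, $v^*$ is a subsolution, so $v=v^*$.

Suppose that $\zeta$ touches $v_*$ from below at a point $X=(t,x)$, with $\zeta(X)=v_*(X)=k-1$, and violates the supersolution inequality. Then $D\zeta(X)\ne0$. Also $(v^+)_*(X)\ge k$, since otherwise $\zeta$ would touch $(v^+)_*$ too. For small $\eta>0$ put $\tilde\zeta=\zeta+\eta-|\cdot-X|^2$, and replace $v$ by $\max(v,k)$ on $\{\tilde\zeta\ge k-1\}$ near $X$. This changes $v$ only within distance $\sqrt\eta$ of $X$. At a modified point, the space-time gradient of any test function is a non-negative multiple of $D\tilde\zeta$, for which the strict inequality persists by Fatou's lemma. We obtain a larger subsolution below $v^+$, a contradiction. The other properties follow from the construction.
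\end{proof}

\section{Preliminary results}\label{s3}

\subsection{Formal ansatz}

Near a line $x_2=f(t,x_1)$ we expect $u^\e\simeq\phi(\xi)$, with $\xi=(f-x_2)/(\e a(f_x))$. This function is a superposition of sharp parallel dislocations with density $\phi'$. At distance $b$, the stress of each of them contains a term of order $1/b$, a multiple of $f_{xx}\log|b|$, and a finite part. The first term balances $W'(\phi)/\e$. The rest can be absorbed by a corrector once its average against $\phi'$ matches the velocity.

Averaging the logarithm produces $\log(\ell a)$ in \eqref{radius}, and the finite part produces $\beta$. The term $a'^2/(2\pi a)$ appears because the width of the core varies with the orientation.

\subsection{The layer solution and the correctors}

We use the following known facts. Problem \eqref{layer} has a unique solution. It is smooth with bounded derivatives, and
\begin{equation}\label{decay}
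\frac c{1+\xi^2}\le\phi'(\xi)\le\frac C{1+\xi^2},\qquad|\phi''(\xi)|\le\frac C{1+\xi^2};
\end{equation}
see \cite{CS} and \cite[Lemma 2.1]{PV2}. The operator $\mathcal L=-L_1+W''(\phi)$ satisfies $\mathcal L\phi'=0$ and is coercive on the $L^2$-orthogonal complement of $\phi'$ \cite[Section 6.2]{GM}. Hence for $G\in H^2(\R)$ orthogonal to $\phi'$, the equation $\mathcal L\psi=G$ has a solution with $\|\psi\|_{C^2}\le C\|\psi\|_{H^3}\le C\|G\|_{H^2}$.

Recall that $L_1\phi(\xi)=-\frac1\pi\PV\int\frac{\phi'(s)}{\xi-s}ds$. Define
$$G_1=-\int\phi'(s)\log|\xi-s|\,ds,\qquad G_2=\PV\int\frac{s\,\phi'(s)}{\xi-s}\,ds=-1-\pi\xi W'(\phi),\qquad G_3=\phi'.$$
By \eqref{decay} and $G_1'=\pi W'(\phi)$, these functions are $O(\log(2+|\xi|))$ and have bounded first and second derivatives. Their averages $\bar G_i=\int G_i\phi'$ are
$$\bar G_1=-\log\ell,\qquad\bar G_2=-\tfrac12,\qquad\bar G_3=1/\gamma .$$
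The value of $\bar G_2$ is obtained by symmetrizing the double integral in $\xi$ and $s$.

Let $n_1=\e^{-2/5}$. Choose the constant $\hat G_i$ so that $\chi(\xi/2n_1)(\hat G_i-G_i)$ is orthogonal to $\phi'$, and solve $\mathcal L\psi_i=\chi(\xi/2n_1)(\hat G_i-G_i)$. We obtain
\begin{equation}\label{corr}
\mathcal L\psi_i=\bar G_i-G_i+O(\e^{2/5}|\log\e|)\ \mbox{ for }|\xi|\le2n_1,\qquad\|\psi_i\|_{C^2}\le C\e^{-1/5}|\log\e| .
\end{equation}

\subsection{The force on a graph}

Fix an orthonormal frame. For $f:\R\to\R$, let $F_\e[f](x_1)$ be the integral in \eqref{DD} at $(x_1,f(x_1))$ for the single dislocation bounding $\{x_2\le f(x_1)\}$. Put $p=f'(x_1)$ and $E(z)=f(x_1+z)-f(x_1)-pz$. The tangent half-plane exerts no force, because $J_\e$ is even. Therefore
$$F_\e[f](x_1)=\int_\R\int_{pz}^{pz+E(z)}J_\e(z,y)\,dy\,dz .$$
The linearization at $f=0$ is
$$\A f(x_1)=\int_\R\big(f(x_1+z)-f(x_1)\big)J_\e(z,0)\,dz=\int_\R E(z)J_\e(z,0)\,dz .$$
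Since $J_\e(\cdot,0)$ is non-negative and integrable, $\exp(t\A)$ is the convolution with a probability measure for $t\ge0$.

\begin{lem}\label{lin}{\bf (Linearization)}\\
If $|f'|\le\omega\le1$ and $|f''|\le B$ on $\R$, then
$$|\A f|\le C(\omega+B|\log\e|),\qquad|F_\e[f]-\A f|\le C\omega(1+B|\log\e|).$$
\end{lem}

\begin{proof}
We have $|E(z)|\le\min(Bz^2,2\omega|z|)$, which gives the first bound. In the double integral $|y|\le\omega|z|$. Hence $|J_\e(z,y)-J_\e(z,0)|\le C\omega|z|^{-3}1_{\{|z|>c\e\}}$, except for $z$ in a subset of $\{c\e\le|z|\le C\e\}$ of measure at most $C\omega\e$. This subset contributes at most $C\omega B$.
\end{proof}

We now take $x_1=0$ and $\rho=\e^{1/8}$, and define
$$I(f,b)=\int_\R\int_{b+pz}^{b+pz+E(z)}K(z,y)\,dy\,dz,\qquad\Phi[f]=\int_{|z|>\rho}\int_0^{f(z)-f(0)}K(z,y)\,dy\,dz .$$
Thus $I(f,b)$ is the difference between the stresses of the subgraph and of its tangent half-plane, at height $b$ below the line. We write $\kappa=f''(0)$, and $r_p$ for the value of $r$ in the direction $(1,p)$.

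\begin{lem}\label{near}{\bf (Stress near a curved line)}\\
Assume that $|f'|\le2$ and $|f''|,|f'''|\le B$, with $1\le B\le\e^{-1/2}$. Let $0<|b|\le C\rho^2$. Then
\begin{align}
I(f,b)&=\Phi[f]+\kappa K(1,p)\log\frac\rho{|b|}+\kappa\beta(p)+O(B^2\rho),\label{n1}\\
F_\e[f](0)&=\Phi[f]+\kappa K(1,p)\log\frac{\rho\sqrt{1+p^2}}{\e r_p}+O(B^2\rho).\label{n2}
\end{align}
The integral defining $I(f,b)$ converges absolutely, with bound $CB^2|\log|b||$. Moreover $|\Phi[f]-\Phi[\tilde f]|\le C\|f'-\tilde f'\|_\infty/\rho$ for any Lipschitz function $\tilde f$.
\end{lem}

\begin{proof}
We use $K(z,y)\le C|z|^{-3}$ and $|\partial_yK(z,y)|\le C|z|^{-4}$. The first bound gives the last assertion.

The function $z\mapsto\int_0^{pz}K(z,y)dy$ is odd. So the region $|z|>\rho$ contributes exactly $\Phi[f]$ to $F_\e[f](0)$. It contributes $\Phi[f]+O(B|b|/\rho)$ to $I(f,b)$.

For $|z|<\rho$ we have $E(z)=\frac12\kappa z^2+O(B|z|^3)$. The inner integral in $I(f,b)$ is therefore
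$$\tfrac12\kappa z^2K(z,b+pz)+O(B^2)=\frac{\kappa K(1,p+b/z)}{2|z|}+O(B^2).$$
The substitution $y=b/z$ gives
$$\int_{|z|<\rho}\frac{K(1,p+b/z)}{2|z|}dz=\int_{|y|>|b|/\rho}\frac{K(1,p+y)}{2|y|}dy=K(1,p)\log\frac\rho{|b|}+\beta(p)+O\Big(\frac{|b|}\rho\Big).$$
This proves \eqref{n1}. The same estimates with absolute values give the absolute convergence.

For \eqref{n2}, let $z_\e=\e r_p/\sqrt{1+p^2}$. On the range of integration, $J_\e=K$ if $|z|>z_\e(1+CB\e)$, and $J_\e=0$ if $|z|<z_\e(1-CB\e)$. The values of $z$ in between contribute $O(B^2\e)$. It remains to integrate $\kappa K(1,p)/(2|z|)+O(B^2)$ over $z_\e<|z|<\rho$.
\end{proof}

We shall need the smooth function
$$\Delta(p)=K(1,p)\log\frac{r_p}{\ell\,a(p)\sqrt{1+p^2}}+\beta(p)-\frac{a'(p)^2}{2\pi a(p)} .$$
Definition \eqref{radius} says exactly that $\Delta(0)=0$ in every frame. So there is $C_0$ such that
\begin{equation}\label{Delta}
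\gamma\,a(p)\,|\Delta(p)|\le C_0|p|\qquad\mbox{for }|p|\le1,\mbox{ in every frame.}
\end{equation}

\subsection{Approximate solutions}

Let $Q=\e^{-\theta_0}$, where $\theta_0\in(0,\frac1{100})$ is an absolute constant fixed in Section \ref{s6}.

\begin{defi}\label{app}{\bf (Approximate sub and supersolutions)}\\
A bounded upper semicontinuous function $v:[0,\infty)\times\R^2\to\Z$ is an approximate subsolution if it has the following property in every orthonormal frame, with any origin.

Let $k\in\Z$, $0\le t_0<t_1\le t_0+1$, $Q^{-1}\le h\le R/2\le1$ and $|S|\le Q$. Let $f$ be smooth on $[t_0,t_1]\times\R$, with $|f_x|\le1$ and all derivatives of orders $1$ to $4$ bounded by $Q$. Put $\Theta=k-1+1_{\{x_2\le f(t,x_1)\}}$. Suppose that for all $t\in[t_0,t_1)$:
\begin{itemize}
\item[(a)] $v\le k$ in $D_R$, $\ v\le\Theta$ in $D_R\setminus D_h$, and $v(t_0,\cdot)\le\Theta(t_0,\cdot)$ in $D_R$;
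\item[(b)] $\sigma(t,x)+\int_{y\notin D_R}K(y-x)(v-\Theta)(t,y)\,dy\le S$ for $x\in D_h$;
\item[(c)] $f_t\ge\gamma\,a(f_x)\big(S+F_\e[f]\big)+C_0|f_xf_{xx}|+Q^{-1}$ for $|x_1|\le h$.
\end{itemize}
Then $v(t_1,x)\le k-1$ at every $x\in D_{h/2}$ with $x_2\ge f(t_1,x_1)+\e^{1/5}$.

We call $v$ an approximate supersolution if $-v$ is an approximate subsolution for the stress $-\sigma$.
\end{defi}

Rotating the frame by $\pi$ gives the explicit form for supersolutions. One takes $\Theta=k-1+1_{\{x_2<f\}}$, replaces $v\le k$ by $v\ge k-1$, reverses the other inequalities in (a), (b), (c), and changes the sign of the last two terms of (c). The conclusion is $v(t_1,x)\ge k$ for $x\in D_{h/2}$ with $x_2\le f(t_1,x_1)-\e^{1/5}$.

\begin{pro}\label{DDapp}{\bf (Dislocation dynamics)}\\
Every subsolution of \eqref{DD} is an approximate subsolution.
\end{pro}

\begin{proof}
Assume (a), (b), (c). Suppose that $v>\Theta$ somewhere in $[t_0,t_1)\times D_h$. For small $\eta>0$, the function $\zeta=f+\eta/(t_1-t)-x_2$ has a negative minimum on $\{v\ge k\}\cap([t_0,t_1)\times\overline{D_h})$, attained at some $(t^*,x^*)$. By (a) we have $t^*>t_0$, $x^*\in D_h$ and $v(t^*,x^*)=k$. So $v-\zeta$ has a local maximum there.

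Let $\Theta'\ge\Theta$ be defined like $\Theta$, with the graph raised so as to pass through $x^*$. At time $t^*$ we have $v\le\Theta'$ in $D_R$, and $v\le\Theta'+(v-\Theta)$ outside. Definition \ref{visc} and (b) give $f_t\le\gamma a(f_x)(S+F_\e[f])$, which contradicts (c).

Hence $v\le\Theta$ in $[t_0,t_1)\times D_h$. Suppose that $v(t_1,x)\ge k$ at some $x\in D_{h/2}$ with $x_2>f(t_1,x_1)$. Then $v-t$ has a local maximum at $(t_1,x)$ relative to $\{t\le t_1\}$, which gives $1\le0$.
\end{proof}

\begin{rem}\label{smooth}{\rm
One may replace $J_\e$ by an average of the kernels $J_{\lambda\e}$, with respect to a fixed probability measure that has compact support in $(0,\infty)$ and for which $\log\lambda$ has mean zero. By \eqref{n2}, the force changes by $O(Q^2\e^{1/8})$, which is less than the margin in (c). So Proposition \ref{DDapp}, and hence Theorem \ref{main}, remain true for these smoother cut-offs.}
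\end{rem}

The next result is proved in Section \ref{s6}.

\begin{pro}\label{PNapp}{\bf (Peierls--Nabarro model)}\\
If $u^\e$ is a bounded solution of \eqref{PN}, then $\lfloor u^\e-q\rfloor+1$ is an approximate subsolution.
\end{pro}

\section{The convergence result: proof of Theorem \ref{main}}\label{s4}

In this section
$$M=Q^{1/400},\qquad s=M^{-50},\qquad\tau=M^{-104},$$
and we assume that $\|\sigma\|_\infty,{\rm Lip}(\sigma)\le M$. For small $\e$, the number $M$ exceeds $|\log\e|$ and any given constant, and $\e^{1/5}\le Q^{-20}$.

\begin{lem}\label{speed}{\bf (Finite propagation)}\\
If $v$ is an approximate subsolution with $|v|\le M$, then
$$v(t,x)\le\max_{|y-x|\le s}v(t_0,y)\qquad\mbox{for }0\le t_0\le t\le t_0+\tau .$$
The symmetric statement holds for approximate supersolutions.
\end{lem}

\begin{proof}
After translating and adding an integer, we may assume that $x=0$, that the maximum is $0$, and that $|v|\le2M$. Put
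$$R=\frac s{16M},\qquad h=\frac R2,\qquad V=\frac s{4\tau}=\frac{M^{54}}4,\qquad\rho_j(t)=\frac s2+2jR-V(t-t_0).$$
For integers $1\le j\le2M$ and $t\le t_0+\tau$, we have $s/4\le\rho_j(t)\le3s/4$. We claim that $v(t,y)\le j-1$ for $|y|\le\rho_j(t)$. The case $j=1$ proves the lemma.

Otherwise, by semicontinuity, there is a first time $t_1>t_0$ at which $v(t_1,y)\ge j$ for some $j$ and some $|y|\le\rho_j(t_1)$. The point $y$ lies on the boundary of a disc of radius $\varrho=s/8$ contained in $\{|\cdot|\le\rho_j(t_1)\}$. Take $y$ as the new origin, and choose the frame so that this disc has center $\varrho e_2$.

Let $t'=\max(t_0,t_1-h/V)$ and $t\in[t',t_1)$. The claim for $j+1$, or the bound $v\le2M$, gives $v\le j$ in $D_R$. The claim for $j$ gives $v\le j-1$ in the disc of center $\varrho e_2$ and radius $\varrho+V(t_1-t)$. Consequently
\begin{equation}\label{para}
x\in D_R\ \mbox{ and }\ v(t,x)\ge j\quad\Longrightarrow\quad x_2\le x_1^2/\varrho-V(t_1-t).
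\end{equation}
We apply Definition \ref{app} on $[t',t_1]$, with $k=j$ and
$$f=2\chi(x_1/R)\,x_1^2/\varrho-\tfrac12V(t_1-t)-\e^{1/5}.$$
The right side of \eqref{para} is at most $f$ if $|x_1|\ge h$, or if $t=t_1-h/V$. If $|x_1|<h\le|x_2|$, then \eqref{para} forces $x_2\le-h\le f$. If $t'=t_0$, then $v(t_0,\cdot)\le0$ in $D_R$. Thus (a) holds.

Condition (b) holds with $S=CM/R\le CM^{52}$. We have $|f_x|\le C/M$ and $|f_{xx}|\le C/s$, so $|F_\e[f]|\le CM^{51}$ by Lemma \ref{lin}. As $f_t=M^{54}/8$, condition (c) holds as well. We conclude that $v\le j-1$ at $(t_1,y)$, a contradiction.
\end{proof}

The following proposition is the core of the comparison. Its hypothesis says that $\{v_1\ge k\}$ and $\{v_2\le k-1-j\}$ are at distance at least $(j+1)\delta$, for all $k$ and all $j\ge0$.

\begin{pro}\label{onestep}{\bf (One time step)}\\
Let $v_1$ be an approximate subsolution and $v_2$ an approximate supersolution, with $|v_1|,|v_2|\le M$. Let $M^{-1}\le\delta\le1$, and assume that
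$$v_1(t_0,x)-v_2(t_0,y)\le|x-y|/\delta\qquad\mbox{for all }x,y .$$
Then the same inequality holds at time $t_1=t_0+\tau$, with $\delta$ replaced by $\delta'=\delta-(C_1\Lambda\delta+M^{-3})\tau$.
\end{pro}

\begin{proof}
Suppose that $v_1(t_1,x^*)-v_2(t_1,y^*)=j+1>|x^*-y^*|/\delta'$ for some integer $j\ge0$. We set $R=M^{-7}$ and $h=M^{-20}$.

\step{Step 1: normalization.}
Let $k=v_1(t_1,x^*)$, $d=(j+1)\delta\le2M$ and $\lambda=d-|x^*-y^*|$. Then
\begin{equation}\label{lam}
\lambda>(j+1)(\delta-\delta')\ge(C_1\Lambda d+M^{-3})\tau .
\end{equation}
Choose the frame so that $y^*-x^*=(d-\lambda)e_2$, and put
$$V_1(t,x)=v_1(t,x^*+x),\qquad V_2(t,x)=v_2(t,x^*+de_2+x)+j .$$
These are approximate sub and supersolutions for two translates of $\sigma$, which differ by at most $\Lambda d$. They satisfy $V_1(t_1,0)=k$ and $V_2(t_1,-\lambda e_2)=k-1$. By hypothesis,
\begin{equation}\label{sep}
V_1(t_0,y)-V_2(t_0,y')\le\begin{cases}0&\mbox{if }|y-y'-de_2|<d,\\1&\mbox{if }|y-y'-de_2|<d+\delta.\end{cases}
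\end{equation}
By Lemma \ref{speed}, there are $\bar y,\bar y'$ with $|\bar y|\le s$, $|\bar y'+\lambda e_2|\le s$, $V_1(t_0,\bar y)\ge k$ and $V_2(t_0,\bar y')\le k-1$. The first line of \eqref{sep} gives $\lambda\le2s$, so $|\bar y'|\le3s$. Now apply the second line with one point equal to $\bar y$ or $\bar y'$, and use Lemma \ref{speed} again. This gives
\begin{equation}\label{levels}
V_1\le k\quad\mbox{and}\quad V_2\ge k-1\qquad\mbox{in }[t_0,t_1]\times D_R .
\end{equation}
Finally let $Z(y)=\max_{|z|\le s}V_1(t_0,y+z)$. Lemma \ref{speed} and the first line of \eqref{sep} give
\begin{equation}\label{far}
V_1(t,y)\le Z(y),\qquad V_2(t,y)\ge Z(y+4se_2)\qquad\mbox{on }[t_0,t_1]\times\R^2 .
\end{equation}

\step{Step 2: a $C^{1,1}$ curve between the fronts.}
Let $A$ and $A'$ be the parts of $\{V_1(t_0,\cdot)\ge k\}$ and $\{V_2(t_0,\cdot)\le k-1\}$ in the closed disc of radius $\delta/2$ about $0$. For $y\in A$ and $y'\in A'$, \eqref{sep} gives $2d(y_2-y_2')\le|y-y'|^2$. Since $|y_2-y_2'|\le d$, it follows that $y_2-y_2'\le M(y_1-y_1')^2$. Hence, for $x\in\R$,
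$$\underline w(x):=\sup_{y\in A}\big(y_2-2M(x-y_1)^2\big)\ \le\ \overline w(x):=\inf_{y'\in A'}\big(y_2'+2M(x-y_1')^2\big).$$
Let $G$ be the convex envelope of $\overline w+2Mx^2$. It lies above the convex function $\underline w+2Mx^2$. The second differences of $\overline w+2Mx^2$ with step $z$ are at most $8Mz^2$. The same is true of $G$, as one sees by translating convex combinations. Thus $w_0=G-2Mx^2$ satisfies $\underline w\le w_0\le\overline w$ and $|w_0''|\le4M$. In particular
\begin{equation}\label{between}
A\subset\{x_2\le w_0(x_1)\},\qquad A'\subset\{x_2\ge w_0(x_1)\},\qquad|w_0(x)|\le C(s+Mx^2),
\end{equation}
where the last bound uses $\bar y\in A$ and $\bar y'\in A'$. By interpolation, $|w_0'|\le CMR$ on $[-4R,4R]$.

\step{Step 3: linear evolution of the curve.}
Let $w_1$ be the mollification of $\chi(x/2R)w_0$ by an even kernel at scale $M^{-55}$. Then $|w_1-w_0|\le M^{-108}$ on $[-R,R]$. Put $\mu=\gamma a(0)\le C_1$ and $w(t)=\exp(\mu(t-t_0)\A)w_1$. The semigroup is a contraction of $L^\infty$ and commutes with derivatives. With Lemma \ref{lin} we obtain, on $[t_0,t_1]\times\R$,
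$$|w|\le CMR^2,\qquad|w_x|\le CMR,\qquad|w_{xx}|\le CM,\qquad|w-w_1|\le CM^2\tau\le s .$$
All derivatives of $w$ of order at most $4$ are bounded by $CM^4\|w_1\|_{C^8}\le CM^{335}$. Define
$$S=\sigma(t_0,x^*)+\int_{y\notin D_R}K(y)\big(Z(y)-k+1-1_{\{y_2\le w_1(y_1)\}}\big)dy,$$
$$S^+=S+M^{-4},\qquad S^-=S-\Lambda d-M^{-4},\qquad\Pi(x)=Ms\big(1-\chi(2x/h)\big),$$
$$f^\pm=w\pm\big(\Pi+M^{-108}\big)+\big(\mu S^\pm\pm\tfrac14M^{-3}\big)(t-t_0).$$
We have $|S^\pm|\le CM^8$, $|\Pi'|\le CM^{-29}$ and $|\Pi''|\le CM^{-9}$. So $|f^\pm-w_1|\le2Ms$, and $f^\pm$ satisfy the derivative bounds of Definition \ref{app}. On $|x|\le2h$ we have $|f^\pm|\le CMh^2$. Since $|f^\pm_{xx}|\le CM$, this gives $|f^\pm_x|\le CMh$ on $|x|\le h$.

\step{Step 4: $(f^+,S^+)$ is admissible for $V_1$, and $(f^-,S^-)$ for $V_2$.}
We check (a) for $V_1$; the other case is symmetric. The bound $V_1\le k$ is \eqref{levels}. The condition at time $t_0$ follows from \eqref{between}. If $x\in D_R$ and $V_1(t,x)\ge k$, then $x$ is within distance $s$ of $A$ by Lemma \ref{speed}. Hence $x_2\le w_0(x_1)+2s$. If $|x_1|\ge h$, this is at most $f^+$, because $\Pi=Ms$ there. If $|x_1|<h\le|x_2|$, it forces $x_2\le-h\le f^+$.

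For (b), use \eqref{far} and compare with the definition of $S$. There are four errors.
\begin{itemize}
\item Replacing $K(y-x)$ by $K(y)$, for $x\in D_h$, costs $CMh/R^2=CM^{-5}$.
\item Replacing $Z(y+4se_2)$ by $Z(y)$ costs $CMs/R^2$, by a change of variables.
\item Replacing $f^\pm$ by $w_1$ costs $CMs/R^2$, since both graphs lie in $\{|y_2|<R\}$.
\item Freezing $\sigma$ costs $CMh$, plus $\Lambda d$ in the case of $V_2$.
\end{itemize}
Apart from $\Lambda d$, their sum is less than $M^{-4}$. So (b) holds.

For (c), Lemma \ref{lin} gives $|F_\e[f^\pm]|\le CM^2$ and
$$|F_\e[f^\pm]-\A w|\le CM^3R+|\A\Pi|\le CM^{-4}.$$
On $|x_1|\le h$ we have $|\gamma a(f^\pm_x)-\mu|\le CM^{-19}$ and $|f^\pm_xf^\pm_{xx}|\le CM^{-18}$. Therefore
$$f^\pm_t-\gamma a(f^\pm_x)\big(S^\pm+F_\e[f^\pm]\big)=\pm\tfrac14M^{-3}+O(M^{-4}),$$
and (c) follows.

\step{Step 5: conclusion.}
Since $V_1(t_1,0)=k$, we must have $f^+(t_1,0)+\e^{1/5}>0$. Since $V_2(t_1,-\lambda e_2)=k-1$, we must have $f^-(t_1,0)-\e^{1/5}<-\lambda$. Subtracting,
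$$\lambda<2\e^{1/5}+2M^{-108}+\big(\mu\Lambda d+2\mu M^{-4}+\tfrac12M^{-3}\big)\tau\le(C_1\Lambda d+M^{-3})\tau .$$
This contradicts \eqref{lam}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\theta=\theta_0/1200$, so that $M=\e^{-3\theta}$. It is enough to prove the upper bound. Indeed $-u^\e$ solves \eqref{PN} with the potential $W(-\,\cdot)$ and the stress $-\sigma$, and this potential has the same $\gamma$ and $\ell$.

The constants $\pm(\lceil\e^{-\theta}\rceil+q)$ are super and subsolutions of \eqref{PN}, because $\pm W'(\pm q)/\e\ge c\e^{-1/3}$. So $v_1=\lfloor u^\e-q\rfloor+1$ satisfies $|v_1|\le2\e^{-\theta}$. For an integer $n$, the inequality $v_1\le n$ is equivalent to $u^\e<n+q$. By Propositions \ref{PNapp} and \ref{DDapp}, $v_1$ is an approximate subsolution and $v_2=\overline v$ is an approximate supersolution.

Let $\delta_0=\delta\e^\theta/4$. We have $v_1(0,x)\le v_2(0,y)$ if $|x-y|\le\delta$. Otherwise $v_1(0,x)-v_2(0,y)\le4\e^{-\theta}\le|x-y|/\delta_0$. Define $\delta_{i+1}=\delta_i-(C_1\Lambda\delta_i+M^{-3})\tau$. For $i\tau\le T$,
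$$\delta_i\ge\delta_0(1-C_1\Lambda\tau)^i-M^{-3}T\ge\tfrac18\e^{2\theta}-M^{-2}\ge M^{-1}.$$
By Proposition \ref{onestep} and induction, $v_1(i\tau,x)-v_2(i\tau,y)\le M|x-y|$ for these $i$. For $t\in[i\tau,(i+1)\tau]$, Lemma \ref{speed} then gives $v_1(t,x)-v_2(t,x)\le2Ms<1$. Hence $v_1\le\overline v$ on $[0,T]\times\R^2$, which means $u^\e<\overline v+q$.
\end{proof}

\section{Proof of the corollaries}\label{s5}

\begin{proof}[Proof of Corollary \ref{rate}]
We use Proposition \ref{perron} with the same $N$ for all $\lambda$. Put $\eta=3B\delta$; we may assume $\eta<\frac12$. Let $u_0$ be $\delta$-close to $\lfloor w_0-\lambda\rfloor$. For $|x-y|\le\delta$,
$$\lfloor w_0(y)-\lambda-\eta\rfloor-q<u_0(x)<\lceil w_0(y)-\lambda+\eta\rceil-1+q .$$
The function $\lceil w_0-\lambda+\eta\rceil-1$ is lower semicontinuous, so it is at most $(v^{\lambda-\eta})_*(0,\cdot)$. Theorem \ref{main} gives $v^{\lambda+\eta}-q<u^\e<v^{\lambda-\eta}+q$.

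For fixed $(t,x)$, the map $\lambda\mapsto v^\lambda(t,x)$ is integer-valued and non-increasing, and $v^{\lambda-1}=v^\lambda+1$. It therefore has one jump per period. So $v^{\lambda+\eta}=v^\lambda=v^{\lambda-\eta}$ at $(t,x)$, except for a set of $\lambda\in[0,1]$ of measure at most $2\eta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{loop}]
Here $r={\rm e}\ell/2$. In polar coordinates, the integral in \eqref{DD} for a disc of radius $\rho\ge\e r/2$ is
$$F(\rho)=-\frac1{2\pi\rho}\left(\frac\pi2+\int_{\e r/2\rho}^1\frac{\arcsin y}{y^2}\,dy\right)=-\frac1{2\pi\rho}\left(\log\frac{8\rho}{\e\ell}+O\Big(\frac{\e^2}{\rho^2}\Big)\right).$$
For smaller $\rho$ it is $F=-1/(2\e r)$. Let $\rho'=\gamma F(\rho)$ until $\rho$ vanishes. The characteristic function of the closed disc of radius $\rho(t)$, extended by $0$ after that time, is a subsolution. That of the open disc is a supersolution.

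Apply Theorem \ref{main} with $T=1$, $\delta=\e^\theta$ and initial radii $R_0\pm3\delta$. Once $u^\e\le q$, this bound persists by comparison. So $T_\e$ lies between the extinction times $\int_0^{R_0\pm3\delta}d\rho/(\gamma|F(\rho)|)$. The range $\rho<\sqrt\e$ and the error term in $F$ contribute $O(\e)$. The change of initial radius contributes $O(\delta)$.
\end{proof}

\section{The barrier: proof of Proposition \ref{PNapp}}\label{s6}

Let $u=u^\e$ and $v=\lfloor u-q\rfloor+1$, so that $u<v+q$. Let $k,t_0,t_1,h,R,S,f$ satisfy the hypotheses of Definition \ref{app}. We write $O_Q(X)$ for a quantity bounded by $CQ^NX$, where $N$ is an absolute constant. Factors $|\log\e|$ are absorbed in this notation.

\step{Step 1: the barrier.}
Recall that $n_1=\e^{-2/5}$, and let $n_2=\e^{-3/4}$. With $H$ the Heaviside function, we truncate the layer and the correctors:
$$\tilde\phi=H+(\phi-H)\chi(\xi/n_2),\qquad\tilde\psi_i=\chi(2\xi/n_2)\,\psi_i .$$
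The function $\tilde\phi$ is non-decreasing. It equals $\phi$ for $|\xi|\le n_2$ and $H$ for $|\xi|\ge2n_2$, and it satisfies the upper bounds in \eqref{decay}. The difference $\tilde\phi-\phi$ is $O(n_2^{-1})$, and its first two derivatives are $O(n_2^{-2})$. Splitting the integral defining $L_1$ at distances $1$ and $n_2$, we get
\begin{equation}\label{trunc}
L_1\tilde\phi=W'(\phi)+O_Q(\e^{3/2}).
\end{equation}
Write $p=f_x$, $\kappa=f_{xx}$, $\alpha=a(p)$, and
$$\xi=\frac{f+\frac12\e^{1/5}-x_2}{\e\alpha},\qquad c_1=-\kappa K(1,p),\qquad c_2=-\frac{\kappa\,a'(p)^2}{\pi\alpha},\qquad c_3=\frac{f_t}\alpha .$$
Let $\zeta=1-\frac12(t-t_0)\chi(2x_1/h)\chi(2x_2/h)$. Then $\frac12\le\zeta\le1$, and $\zeta=1$ if $t=t_0$ or $x\notin D_h$. The barrier is
$$U=k-1+U_0+\Psi+\Gamma,$$
$$U_0=\tilde\phi(\xi),\qquad\Psi=\e\sum_{i=1}^3c_i\tilde\psi_i(\xi),\qquad\Gamma=q\,\zeta\,\big(1-\chi(\xi/n_1)\big).$$
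By \eqref{corr} we have $\Psi=O_Q(\e^{4/5})$. We claim that
\begin{align}
&U\ge\Theta+q&&\mbox{wherever }\zeta=1,\label{above}\\
&U<k-1+q&&\mbox{if }t=t_1,\ x\in D_{h/2}\mbox{ and }x_2\ge f+\e^{1/5}.\label{below}
\end{align}
In \eqref{below} we have $\xi\le-2n_2$, so $U=k-1+q\zeta$ with $\zeta<1$.

For \eqref{above}, note that $U=k+q$ if $\xi\ge2n_2$. Otherwise $x_2>f$, and $\Theta=k-1$. On the support of $\Psi$, \eqref{decay} gives $U_0\ge c\e^{3/4}\ge|\Psi|$. This settles the case $|\xi|\ge2n_1$, where $\Gamma=q$. If $|\xi|\le2n_1$, then $U_0\ge c\e^{2/5}\ge q+|\Psi|$.

\step{Step 2: the stress of the layer.}
Fix $(t,x)$ with $|\xi|\le4n_2$. We show that
\begin{equation}\label{key}
LU_0=\frac1\e W'(\phi(\xi))+F_\e[f]+\kappa\Delta(p)-\sum_{i=1}^2c_i\big(G_i(\xi)-\bar G_i\big)+O_Q(\e^{1/8}).
\end{equation}
For $|s|\le2n_2$, let $f_s=f+\frac12\e^{1/5}-\e s\alpha$. Then
$$U_0(y)=\int\tilde\phi'(s)\,1_{\{y_2<f_s(y_1)\}}\,ds .$$
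At $x_1$, the graph of $f_s$ lies at height $b_s=\e\alpha(\xi-s)=O(\e^{1/4})$ above $x$, and has slope $p_s=p-\e s\,a'(p)\kappa$. The stress of its tangent half-plane at $x$ is $a(p_s)L_1H(b_s)=-a(p_s)/(\pi b_s)$. Taking $x_1$ as origin in Lemma \ref{near}, we obtain
\begin{equation}\label{cake}
LU_0(x)=-\PV\int\tilde\phi'(s)\frac{a(p_s)}{\pi b_s}\,ds+\int\tilde\phi'(s)\,I(f_s,b_s)\,ds .
\end{equation}
To justify this, restrict $K$ to $|z|>\eta$, use Fubini's theorem, and let $\eta\to0$. The second integral converges by Lemma \ref{near}. The truncated stress of a half-plane of slope $p$ at height $b$ equals $-a(p)/(\pi b)$ for $|b|>C\eta$. It is odd in $b$, and it is $O(1/\eta)$ together with its derivative in $p$. So the range $|b_s|\le C\eta$ contributes nothing in the limit.

In the first integral of \eqref{cake}, write
$$a(p_s)=\alpha-\e s\,a'(p)^2\kappa+\mathcal R(s),\qquad\mathcal R=O_Q(\e^2s^2),\quad\mathcal R'=O_Q(\e^2|s|).$$
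The function $\tilde\phi'\mathcal R$ and its derivative are $O_Q(\e^2)$, with support in $|s|\le2n_2$. So $\mathcal R$ contributes $O_Q(\e)$. By \eqref{trunc}, the first term of \eqref{cake} equals
$$\frac1\e L_1\tilde\phi(\xi)-c_2\big(-1-\pi\xi L_1\tilde\phi(\xi)\big)+O_Q(\e)=\frac1\e W'(\phi)-c_2G_2(\xi)+O_Q(\e^{1/2}).$$

In the second integral we use \eqref{n1}. The first two derivatives of $f_s-f$ are $O_Q(\e^{1/4})$, so $\Phi[f_s]=\Phi[f]+O_Q(\e^{1/8})$. Also $\int\tilde\phi'(s)\big|\log|\xi-s|\big|\,ds=O_Q(1)$, and $-\int\tilde\phi'(s)\log|\xi-s|\,ds=G_1(\xi)+O_Q(\e^{3/4})$. The second term of \eqref{cake} therefore equals
$$\Phi[f]+\kappa K(1,p)\log\frac{\e^{1/8}}{\e\alpha}+\kappa\beta(p)-c_1G_1(\xi)+O_Q(\e^{1/8}).$$
Eliminate $\Phi[f]$ with \eqref{n2}, and use $\bar G_1=-\log\ell$ and $\bar G_2=-\frac12$. This gives \eqref{key}.

\step{Step 3: the other terms.}
We still assume $|\xi|\le4n_2$. For $|z|\le1$,
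$$\e\xi(x+z)-\e\xi(x)=P\cdot z+O_Q(|z|^2),\qquad P=\frac{(p,-1)}\alpha+O_Q(\e^{1/4}).$$
In particular $m(P)=1+O_Q(\e^{1/4})$. We compare $\tilde\psi_i(\xi(x+z))$ with the planar function $\tilde\psi_i(\xi+P\cdot z/\e)$, using
$$\int_{\R^2}\min(1,|z|^2/\e)\,|z|^{-3}dz\le C\e^{-1/2}.$$
With \eqref{corr}, this yields
$$\e L[\tilde\psi_i(\xi(\cdot))](x)=m(P)L_1\tilde\psi_i(\xi)+O_Q(\e^{3/10})=L_1\tilde\psi_i(\xi)+O_Q(\e^{1/20}).$$
For $\varphi=\tilde\psi_i(\xi(\cdot))$ we have
$$L(c_i\varphi)=c_iL\varphi+\varphi Lc_i+\int\big(c_i(x+z)-c_i(x)\big)\big(\varphi(x+z)-\varphi(x)\big)K(z)\,dz .$$
The last two terms are $O_Q(\e^{-1/5})$, since $\varphi=O_Q(\e^{-1/5})$ and $\nabla\varphi=O_Q(\e^{-6/5})$. Consequently
\begin{equation}\label{LPsi}
L\Psi=\sum_ic_iL_1\tilde\psi_i(\xi)+O_Q(\e^{1/20}).
\end{equation}
The remaining estimates hold at every point. We have $|\Gamma|\le q$ and $D^2\Gamma=O_Q(q(\e n_1)^{-2})$, so
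\begin{equation}\label{rest}
L\Gamma=O_Q\Big(\frac q{\e n_1}\Big)=O_Q(\e^{1/15}),\qquad\e U_t=c_3\tilde\phi'(\xi)+O_Q(\e^{4/5}).
\end{equation}

\step{Step 4: $U$ is a strict supersolution.}
We show that, for $t\in[t_0,t_1)$ and $x\in D_h$,
\begin{equation}\label{super}
\mathcal N:=\e U_t-LU+\frac1\e W'(U)>S .
\end{equation}

\noindent{\bf Case 1: $|\xi|\le2n_1$.} Here $\tilde\phi=\phi$, $\tilde\psi_i=\psi_i$ and $L_1\tilde\psi_i=L_1\psi_i+O_Q(\e^{1/2})$. Since $W''(\phi)>0$ on the support of $\Gamma$, Taylor's formula gives
$$\frac1\e W'(U)\ge\frac1\e W'(\phi)+W''(\phi)\sum_ic_i\psi_i-O_Q(\e^{1/3}).$$
Combining this with \eqref{key}, \eqref{LPsi}, \eqref{rest} and then \eqref{corr}, we get
\begin{align*}
\mathcal N&\ge c_3\bar G_3-F_\e[f]-\kappa\Delta(p)+\sum_{i=1}^3c_i\big(G_i-\bar G_i+\mathcal L\psi_i\big)-O_Q(\e^{1/20})\\
&\ge\frac{f_t}{\gamma\alpha}-F_\e[f]-\kappa\Delta(p)-O_Q(\e^{1/20}).
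\end{align*}
By hypothesis (c) and \eqref{Delta}, we conclude that $\mathcal N\ge S+c/Q-O_Q(\e^{1/20})$.

\smallskip\noindent{\bf Case 2: $|\xi|\ge2n_1$.} Now $U_0$ is within $C\e^{2/5}$ of an integer, and $q/4\le\Psi+\Gamma\le2q$. Hence $W'(U)\ge W'(U_0)+cq$.

If $|\xi|\le4n_2$, then \eqref{key}, \eqref{LPsi} and $\tilde\phi-\phi=O(\e^{3/4})$ give
$$L(U_0+\Psi)-\frac1\e W'(U_0)=O_Q(\e^{-1/4}).$$
If $|\xi|\ge4n_2$, the same bound holds, because $U_0+\Psi$ equals a constant integer in a disc of radius $c\e^{1/4}$ about $x$. With \eqref{rest}, we find $\mathcal N\ge c\e^{-1/3}-O_Q(\e^{-1/4})$, while $S\le Q$.

\smallskip
Only finitely many absolute exponents $N$ have appeared. We fix $\theta_0$ so small that $(N+2)\theta_0<\frac1{20}$ for all of them. Then \eqref{super} holds in both cases for small $\e$.

\step{Step 5: conclusion.}
By (a) and \eqref{above}, we have $u<\Theta+q\le U$ on $\{t_0\}\times D_R$ and on $[t_0,t_1)\times(D_R\setminus D_h)$. Suppose that $u$ reaches $U$ in $D_h$ before time $t_1$, and let $(t^*,x^*)$ be a first contact point. The viscosity inequality for \eqref{PN}, with test function $U$ in $D_R$, gives
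$$\mathcal N(t^*,x^*)\le\sigma(t^*,x^*)+\int_{y\notin D_R}K(y-x^*)(u-U)(t^*,y)\,dy .$$
Outside $D_R$ we have $u-U\le v+q-U\le v-\Theta$, by \eqref{above}. So the right side is at most $S$ by (b). This contradicts \eqref{super}.

By continuity, $u(t_1,\cdot)\le U(t_1,\cdot)$ in $D_h$. At the points described in \eqref{below} we obtain $u<k-1+q$, that is, $v\le k-1$. This proves Proposition \ref{PNapp}.\qed

\begin{thebibliography}{99}\small

\bibitem{AHLM} O.~Alvarez, P.~Hoch, Y.~Le Bouar, R.~Monneau. Dislocation dynamics: short-time existence and uniqueness of the solution. {\em Arch. Ration. Mech. Anal.} 181:449--504, 2006.

\bibitem{BI} G.~Barles, C.~Imbert. Second-order elliptic integro-differential equations: viscosity solutions' theory revisited. {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 25:567--585, 2008.

\bibitem{BS} G.~Barles, P.~E.~Souganidis. A new approach to front propagation problems: theory and applications. {\em Arch. Rational Mech. Anal.} 141:237--296, 1998.

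\bibitem{Br} L.~M.~Brown. The self-stress of dislocations and the shape of extended nodes. {\em Phil. Mag.} 10:441--466, 1964.

\bibitem{CS} X.~Cabr\'e, J.~Sol\`a-Morales. Layer solutions in a half-space for boundary reactions. {\em Comm. Pure Appl. Math.} 58:1678--1732, 2005.

\bibitem{CaS} L.~Caffarelli, P.~E.~Souganidis. A rate of convergence for monotone finite difference approximations to fully nonlinear, uniformly elliptic PDEs. {\em Comm. Pure Appl. Math.} 61:1--17, 2008.

\bibitem{CAWB} W.~Cai, A.~Arsenlis, C.~R.~Weinberger, V.~V.~Bulatov. A non-singular continuum theory of dislocations. {\em J. Mech. Phys. Solids} 54:561--587, 2006.

\bibitem{DFM} F.~Da Lio, N.~Forcadel, R.~Monneau. Convergence of a non-local eikonal equation to anisotropic mean curvature motion. {\em J. Eur. Math. Soc.} 10:1061--1104, 2008.

\bibitem{DKP} L.~De Luca, A.~Kubin, M.~Ponsiglione. Convergence of supercritical fractional flows to the mean curvature flow. arXiv:2102.13041.

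\bibitem{DFV} S.~Dipierro, A.~Figalli, E.~Valdinoci. Strongly nonlocal dislocation dynamics in crystals. {\em Comm. Partial Differential Equations} 39:2351--2387, 2014.

\bibitem{DPV} S.~Dipierro, G.~Palatucci, E.~Valdinoci. Dislocation dynamics in crystals: a macroscopic theory in a fractional Laplace setting. {\em Comm. Math. Phys.} 333:1061--1105, 2015.

\bibitem{FIM} N.~Forcadel, C.~Imbert, R.~Monneau. Homogenization of some particle systems with two-body interactions and of the dislocation dynamics. {\em Discrete Contin. Dyn. Syst.} 23:785--826, 2009.

\bibitem{GaM} A.~Garroni, S.~M\"uller. A variational model for dislocations in the line tension limit. {\em Arch. Ration. Mech. Anal.} 181:535--578, 2006.

\bibitem{GB} S.~D.~Gavazza, D.~M.~Barnett. The self-force on a planar dislocation loop in an anisotropic linear-elastic medium. {\em J. Mech. Phys. Solids} 24:171--185, 1976.

\bibitem{GM} M.~d.~M.~Gonz\'alez, R.~Monneau. Slow motion of particle systems as a limit of a reaction-diffusion equation with half-Laplacian in dimension one. {\em Discrete Contin. Dyn. Syst.} 32:1255--1286, 2012.

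\bibitem{HP} E.~Hasani, S.~Patrizi. Interacting fronts in the strongly nonlocal Allen--Cahn equation. arXiv:2609.35666.

\bibitem{Il} T.~Ilmanen. The level-set flow on a manifold. {\em Proc. Sympos. Pure Math.} 54, Part 1, 193--204, 1993.

\bibitem{IS} C.~Imbert, P.~E.~Souganidis. Phasefield theory for fractional diffusion-reaction equations and applications. Preprint hal-00408680, 2009.

\bibitem{Is} H.~Ishii. Perron's method for Hamilton--Jacobi equations. {\em Duke Math. J.} 55:369--384, 1987.

\bibitem{MeP} P.~van Meurs, S.~Patrizi. Discrete dislocation dynamics with annihilation as the limit of the Peierls--Nabarro model in one dimension. {\em SIAM J. Math. Anal.} 56, 2024.

\bibitem{PS} S.~Patrizi, T.~Sangsawang. From the Peierls--Nabarro model to the equation of motion of the dislocation continuum. {\em Nonlinear Anal.} 202:112096, 2021.

\bibitem{PaV} S.~Patrizi, E.~Valdinoci. Crystal dislocations with different orientations and collisions. {\em Arch. Ration. Mech. Anal.} 217:231--261, 2015.

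\bibitem{PV1} S.~Patrizi, M.~Vaughan. The discrete dislocation dynamics of multiple dislocation loops. arXiv:2406.14793.

\bibitem{PV2} S.~Patrizi, M.~Vaughan. A convergence result for the derivation of front propagation in nonlocal phase field models. arXiv:2406.14788.

\bibitem{Sl} D.~Slep\v cev. Approximation schemes for propagation of fronts with nonlocal velocities and Neumann boundary conditions. {\em Nonlinear Anal.} 52:79--115, 2003.

\end{thebibliography}
\end{document}
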